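\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ep}{\varepsilon}

\title{Amenable actions of torsion-free groups\\ on Kirchberg algebras}
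\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the amenable outer actions of any countable torsion-free exact
group $G$ on Kirchberg algebras by principal bundles over $BG$.
For unital algebras, exactness is necessary for such actions to exist.
The main step is the strong Baum--Connes conjecture
for amenable actions of exact groups on noncommutative $C^*$-algebras.
\end{abstract}

\section{Introduction}

A Kirchberg algebra is a $C^*$-algebra that is separable, nuclear, simple
and purely infinite.
Kirchberg and Phillips reduced the isomorphism problem for these algebras
to $KK$-theory (see \cite{Ga}), and one expects their symmetries
to be governed by topology as well.

The first result of this kind is Nakamura's classification of
outer $\Z$-actions \cite{N}.
Izumi and Matui \cite[Theorem 8.6]{IM1} then proved that
the locally $KK$-trivial outer $\Z^2$-actions on a unital Kirchberg algebra
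$A$ are classified by $\{x\in KK^1(A,A)\mid K_0(x)([1])=0\}$.
Their invariant is an obstruction class of a principal
$\Aut(A\otimes\K)$-bundle over the torus.
Izumi \cite{I} conjectured that such bundles over $BG$ classify outer actions
of torsion-free amenable groups $G$.
This was established for poly-$\Z$ groups in \cite{IM2}, and in general by
combining a theorem of Meyer \cite[Theorem 3.10]{M} with the dynamical
Kirchberg--Phillips theorem of Gabe and Szab\'o \cite{GS}.

The theorem of Gabe and Szab\'o classifies amenable outer actions of an
arbitrary countable group by their $KK^G$-equivalence classes.
The passage from $KK^G$ to topology, however, has rested on the theorem of
Higson and Kasparov \cite{HK}, and so on the Haagerup property.
For instance, uniqueness of the amenable outer action on $\mathcal O_2$ or
$\mathcal O_\infty$ is proved in \cite{GS} for torsion-free exact groups
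with the Haagerup property.
For general exact groups, Suzuki \cite{Su} obtained uniqueness on
$\mathcal O_2$ among actions absorbing the trivial action on $\mathcal O_2$.
The Haagerup property enters Gardella's recent classification in the stably
finite case \cite{Gar} for the same reason.
This route is closed for infinite groups with property (T), because
for them no proper algebra is $KK^G$-equivalent to $\C$.

The purpose of this paper is to remove the Haagerup property.
Let $G$ be a countable torsion-free group and
let $A$ be a unital Kirchberg algebra.
If $G$ is not exact, then it has no amenable action on $A$ \cite{OS}.
For every exact $G$, we prove that the amenable outer actions of $G$ on $A$
are classified up to $KK$-trivial cocycle conjugacy by the image of
\[
[BG,B\Aut(A)]_0\longrightarrow[BG,B\Aut(A\otimes\K)]_0,
\]
and up to very strong cocycle conjugacy by $[BG,B\Aut(A)]$
(Theorem \ref{unital}).
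We assume neither local $KK$-triviality, nor the universal coefficient theorem,
nor any finiteness of $BG$.
Thus every torsion-free exact group has exactly one amenable outer action on
$\mathcal O_2$, and exactly one on $\mathcal O_\infty$, up to cocycle conjugacy.
If $G$ is a torsion-free subgroup of finite index in $SL_3(\Z)$, then
its amenable outer actions on $\mathcal O_n$ correspond to
$H^2(G,\Z/(n{-}1)\Z)$.
For stable Kirchberg algebras we obtain the classification for all torsion-free
groups that embed coarsely into a Hilbert space (Theorem \ref{stable}).
The uniqueness part also has a version for groups with torsion
(Theorem \ref{unique}).

The idea is as follows.
Tu's theorem \cite{Tu} handles amenable actions on commutative algebras,
but a simple algebra has no center to which it could be applied.
Ozawa and Suzuki \cite[Section 4]{OS} observed that amenability provides
equivariant completely positive maps from any $C(Y)$
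into the central sequence algebra.
We take Ces\`aro means of almost commuting copies of such maps.
Like the macroscopic observables of mean field theory \cite{RW},
these means have asymptotically commutative ranges.
When $Y$ is convex, taking barycenters turns them into a homomorphism.
It follows that an amenable $G$-algebra $A$ is a retract of $C(Y)\otimes A$
in $KK^G$, for every countable group $G$ (Theorem \ref{retract}).
Following Higson \cite{H} and Skandalis, Tu and Yu \cite{STY},
we then choose $Y$ so that Tu's theorem applies to it.
As a byproduct, every exact group satisfies the Baum--Connes conjecture
with coefficients in every amenable action (Corollary \ref{BC}).

The topological part of our argument follows Meyer \cite[Section 3]{M}.
It needs a substitute for the proper algebra of Higson and Kasparov,
which we construct in Section 6.
One case is left open, namely uniqueness on stable algebras for
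groups without a coarse embedding (Remark \ref{open}).

\section{Preliminaries}

Throughout the paper $G$ is a countable discrete group.
A $G$-algebra is a separable $C^*$-algebra with an action of $G$.
Tensor products are minimal and carry diagonal actions.
We write $\K$ for the compact operators on $\ell^2(\N)$,
$\tilde A$ for the unitization of $A$, and $U(A)$ for the unitary group of
its multiplier algebra.
We abbreviate `contractive completely positive' to ccp.
The Kasparov product of $x\in KK^G(A,B)$ and $y\in KK^G(B,C)$ is $x\cdot y$.
The group $\Aut(A)$ has the point-norm topology.
For unital $A$, the unital map $\C\to A$ is denoted by $\iota_A$.

\begin{df}
Let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be actions.
\begin{enumerate}
\item We call $\alpha$ outer if $\alpha_g$ is not inner for any $g\neq e$,
and strongly stable if it is conjugate to $\alpha\otimes\id_\K$.
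\item An $\alpha$-cocycle is a map $u:G\to U(A)$ with
$u_{gh}=u_g\alpha_g(u_h)$. We put $\alpha^u_g=\Ad u_g\circ\alpha_g$.
\item A cocycle conjugacy consists of an isomorphism $\mu:A\to B$ and
an $\alpha$-cocycle $u$ with $\mu\circ\alpha^u_g=\beta_g\circ\mu$.
It is $KK$-trivial if $A=B$ and $KK(\mu)=1_A$.
\item For unital algebras, a cocycle conjugacy is very strong if
there is a continuous path $\{v_t\}_{t\geq0}$ in $U(A)$ with
$u_g=\lim_{t\to\infty}v_t\alpha_g(v_t^*)$ for all $g$.
\end{enumerate}
\end{df}

An action $\alpha:G\curvearrowright A$ is amenable if the induced action on the
center of $A^{**}$ is amenable.
We equip the $A$-bimodule $\ell^2(G,A)$ with the inner product
$\langle\xi,\eta\rangle=\sum_h\xi(h)^*\eta(h)$ and the action
$(g\xi)(h)=\alpha_g(\xi(g^{-1}h))$.

\begin{thm}[{\cite[Sections 2 and 3]{OS}}]\label{OS}
A $G$-algebra $A$ is amenable if and only if there are
finitely supported $\xi_n\in\ell^2(G,A)$ with $\lVert\xi_n\rVert\leq1$ and
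\[
\lVert\langle\xi_n,\xi_n\rangle a-a\rVert\to0,\quad
\lVert\xi_na-a\xi_n\rVert\to0,\quad
\lVert g\xi_n-\xi_n\rVert\to0
\]
for all $a\in A$ and $g\in G$.
If a nonzero unital amenable $G$-algebra exists, then $G$ is exact.
\end{thm}

Amenability passes to cocycle perturbations, invariant corners,
restrictions to subgroups, and tensor products with arbitrary $G$-algebras.

\begin{thm}[{\cite[Theorems D, 5.5 and 6.2]{GS}}]\label{GS}
\begin{enumerate}
\item Every nuclear amenable $G$-algebra is $KK^G$-equivalent to
a stable Kirchberg algebra with an amenable outer action.
\item Let $G$ be exact and let $\beta$ be a strongly stable amenable outer
action on a Kirchberg algebra $B$.
For any $y\in KK^G(\C,B)$, there are a $\beta$-cocycle $u$ and
a nonzero $\beta^u$-invariant projection $q\in B$ such that $y$ is the class
of the Hilbert module $qB$ with the action $b\mapsto u_g\beta_g(b)$.
\item Let $A$ and $B$ be Kirchberg algebras with amenable outer actions and
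let $x\in KK^G(A,B)$ be invertible.
Suppose that both are stable, or that both are unital and $K_0(x)([1])=[1]$.
Then $x$ is induced by a cocycle conjugacy.
In the unital case this can be chosen very strong
if $KK^G(\iota_A)\cdot x=KK^G(\iota_B)$.
\end{enumerate}
\end{thm}

We also need Kirchberg's classification over a space, as proved by Gabe.

\begin{thm}[{\cite[Theorems F and G]{Ga}}]\label{Gabe}
Let $X$ be a second countable locally compact Hausdorff space.
Let $A$ and $B$ be separable nuclear stable $\mathcal O_\infty$-stable
$C^*$-algebras with primitive ideal space $X$.
\begin{enumerate}
\item If $A$ and $B$ are $KK^X$-equivalent, then they are isomorphic
as $C_0(X)$-algebras.
\item If two $C_0(X)$-linear homomorphisms $C_0(X)\to B$ are nonzero in every
fiber and have the same $KK^X$-class, then they are asymptotically unitarily
equivalent by a norm continuous path in $U(B)$.
\end{enumerate}
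\end{thm}

\bigskip

We next recall the Baum--Connes machinery.
Let $\bar\E$ be the compact space of functions $m:G\to[0,1]$ with
$\sum_gm(g)\leq1$, under pointwise convergence, and put
\[
\E=\Bigl\{m\in\bar\E\Bigm|\sum_gm(g)>1/2\Bigr\}.
\]
This open convex subset is a universal proper $G$-space
\cite[Lemma 4.1]{KS}.
A $G$-algebra is proper if it admits the structure of a $G\ltimes\E$-algebra.
Proper algebras are amenable.
We write
\[
p_\E^*:KK^G(A,B)\to
RKK^G(\E;A,B)=KK^{G\ltimes\E}(C_0(\E,A),C_0(\E,B))
\]
for the pull-back functor.
For a second countable locally compact $G$-space $Z$,
a morphism in $KK^{G\ltimes Z}$ is a weak equivalence if it is invertible in
$KK^{H\ltimes Z}$ for every finite subgroup $H$.
The localizing subcategory of $KK^G$ generated by algebras induced from
finite subgroups is denoted by $\CI$.

\begin{thm}[{\cite[Sections 4, 5 and 7]{MN}}]\label{MN}
There is a weak equivalence $\mathsf D\in KK^G(\mathsf P,\C)$ with
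$\mathsf P\in\CI$. Let $\mathsf N$ be its cone.
\begin{enumerate}
\item There is an isomorphism
$RKK^G(\E;A,B)\cong KK^G(\mathsf P\otimes A,B)$ under which $p_\E^*$ is the
product with $\mathsf D\otimes1_A$.
In particular, $p_\E^*$ is bijective if $KK^G_*(\mathsf N\otimes A,B)=0$.
\item A morphism $x$ is a weak equivalence if and only if
$p_\E^*(x)$ is invertible.
\item One has $A\in\CI$ if and only if $\mathsf N\otimes A\cong0$ in $KK^G$.
In this case the Baum--Connes assembly map with coefficients in $A$
is an isomorphism.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite{Tu}, \cite[Theorem 8.5]{MN}}]\label{Tu}
Suppose that $G\ltimes Z$ is amenable or, more generally, acts properly and
isometrically on a continuous field of affine Euclidean spaces.
Then every weak equivalence in $KK^{G\ltimes Z}$ is invertible.
For compact $Z$, the hypothesis holds if $G\ltimes Z$ carries a proper
continuous function conditionally of negative type.
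\end{thm}

Finally, we use the following theorem of Arveson twice.

\begin{thm}[{\cite[Theorem 6]{Ar}, \cite[Appendix C]{BO}}]\label{Arveson}
Let $B$ be a separable $C^*$-algebra and let $I$ be an ideal of
a $C^*$-algebra $D$.
The set of maps $B\to D/I$ having a ccp lift to $D$ is closed in the
point-norm topology.
\end{thm}

\section{Equivariant completely positive liftings}

In this section we show that, for extensions of an amenable $G$-algebra,
a completely positive section need not be equivariant
to be useful in $KK^G$.
We let $\K_G$ be the compact operators on $\ell^2(G)$, with matrix units
$e_{g,h}$ and the action $k\cdot e_{g,h}=e_{kg,kh}$.
In any reduced crossed product, $\lambda_g$ denotes the implementing unitary
and $E$ the canonical conditional expectation.

\begin{lem}\label{lift}
Let $\pi:D\to B$ be an equivariant surjection of $G$-algebras with
a ccp section $\sigma$.
If $B$ is amenable, then $\pi\otimes\id_{\K_G}$ has an equivariant ccp section.
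\end{lem}
\begin{proof}
We first show that $\hat\pi:D\rtimes_rG\to B\rtimes_rG$ has a ccp section.
Let $\xi\in\ell^2(G,B)$ have norm at most one and finite support $F$.
Lift the column $(\xi(h))_{h\in F}$ to a column $(\eta(h))_{h\in F}$ over $D$
of norm at most one, and put
\[
\tau_\xi(x)=\sum_{h,k\in F}
\eta(h)^*\lambda_h\,\sigma(E(\lambda_h^*x\lambda_k))\,\lambda_k^*\eta(k),
\qquad x\in B\rtimes_rG.
\]
The map $x\mapsto[E(\lambda_h^*x\lambda_k)]_{h,k\in F}$ is a compression of the
regular representation.
We obtain $\tau_\xi$ from it by applying $\sigma$ entrywise and
compressing by the contractive column $(\lambda_k^*\eta(k))_k$.
Hence $\tau_\xi$ is ccp.
For $b\in B$ and $g\in G$ we have
\[
\hat\pi(\tau_\xi(b\lambda_g))
=\sum_h\xi(h)^*b\lambda_g\xi(g^{-1}h)
=\langle\xi,b(g\xi)\rangle\lambda_g.
\]
For the sequence $\xi_n$ of Theorem \ref{OS}, the maps
$\hat\pi\circ\tau_{\xi_n}$ therefore converge pointwise to the identity.
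Theorem \ref{Arveson} gives a ccp section $\tau$ of $\hat\pi$.

Now define
\[
s(b\otimes e_{g,h})
=E\bigl(\lambda_g\,\tau(\lambda_g^*b\lambda_h)\,\lambda_h^*\bigr)
\otimes e_{g,h}.
\]
On matrices indexed by a finite subset of $G$, this is a composition of
two conjugations by diagonal unitaries with amplifications of $\tau$ and $E$.
So $s$ extends to a ccp map $B\otimes\K_G\to D\otimes\K_G$.
It is a section because $\pi\circ E=E\circ\hat\pi$.
Replacing $(b,g,h)$ by $(\lambda_kb\lambda_k^*,kg,kh)$ does not change
$\lambda_g^*b\lambda_h$, and $E$ commutes with $\Ad\lambda_k$.
Thus $s$ is equivariant.
\end{proof}

\begin{cor}\label{invertible}
In the setting above, if $\ker\pi$ is equivariantly contractible,
then $KK^G(\pi)$ is invertible.
\end{cor}
\begin{proof}
An extension with an equivariant ccp section gives an exact triangle in $KK^G$
\cite[Section 2.3]{MN}.
Hence $KK^G(\pi\otimes\id_{\K_G})$ is invertible,
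and $\K_G$ is equivariantly Morita equivalent to $\C$.
\end{proof}

\section{Amenable actions and compact convex sets}

Throughout this section, $\alpha:G\curvearrowright A$ is an amenable action
on a separable $C^*$-algebra.
We let $Y$ be a nonempty compact metrizable convex subset of a locally convex
space, on which $G$ acts by affine homeomorphisms.
No assumption is made on $G$, and the action on $Y$ need not be amenable.
We write $(gf)(y)=f(g^{-1}y)$ for $f\in C(Y)$. Put
\[
\mathfrak A(A)=C_b([1,\infty),A)/C_0([1,\infty),A).
\]
This is an ideal of $\mathfrak A(\tilde A)$, and
it contains $A$ as the constant functions.

\begin{lem}\label{mean}
There exists an equivariant homomorphism
$\rho:C(Y)\otimes A\to\mathfrak A(A)$ such that $\rho(1\otimes a)=a$ for all
$a\in A$ and $\rho$ has a ccp lift to $C_b([1,\infty),A)$.
\end{lem}
\begin{proof}
Take $\xi_n$ as in Theorem \ref{OS} and fix $y_0\in Y$.
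For $f\in C(Y)$, let $M_f$ be the operator on $\ell^2(G,A)$ of multiplication
by $h\mapsto f(hy_0)$.
Define unital positive maps $\phi_n:C(Y)\to\tilde A$ by
\[
\phi_n(f)=\langle\xi_n,M_f\xi_n\rangle
+f(y_0)(1-\langle\xi_n,\xi_n\rangle).
\]
For any $\xi\in\ell^2(G,A)$ we have
\begin{align*}
[\langle\xi,M_f\xi\rangle,a]
&=\langle\xi,M_f(\xi a-a\xi)\rangle+\langle a^*\xi-\xi a^*,M_f\xi\rangle,\\
\alpha_g(\langle\xi,M_f\xi\rangle)&=\langle g\xi,M_{gf}(g\xi)\rangle.
\end{align*}
Consequently, for all $f\in C(Y)$, $a\in A$ and $g\in G$,
\begin{equation}
\lVert[\phi_n(f),a]\rVert\to0,\qquad
\lVert(\alpha_g(\phi_n(f))-\phi_n(gf))a\rVert\to0.
\label{central}
\end{equation}

Let $\{f_i\}$ be a dense sequence in the unit ball of $C(Y)$.
By the first half of (\ref{central}), we may pass to a subsequence so that
\[
\lVert[\phi_k(f_i),\phi_l(f_j)]\rVert\leq1/l
\qquad\text{whenever }k<l\text{ and }i,j\leq l.
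\]
Put $\psi_n=(\phi_1+\dots+\phi_n)/n$.
Fix $i,j$, let $l_0=\max\{i,j\}$, and
expand $n^2[\psi_n(f_i),\psi_n(f_j)]$ as a sum over pairs of indices.
The diagonal terms contribute at most $2n$ to the norm, and the terms with
both indices less than $l_0$ at most $2l_0^2$.
For each $l\geq l_0$, the off-diagonal terms whose larger index is $l$
contribute at most $2$. Thus
\begin{equation}
\lVert[\psi_n(f_i),\psi_n(f_j)]\rVert\leq\frac{4n+2l_0^2}{n^2}.
\label{commute}
\end{equation}
The relations (\ref{central}) pass to the means $\psi_n$, and
$\lVert\psi_{n+1}-\psi_n\rVert\leq2/(n+1)$.
Linear interpolation of the $\psi_n$ therefore gives a unital positive map
$\psi:C(Y)\to\mathfrak A(\tilde A)$ whose range commutes with $A$ and which
satisfies
\begin{equation}
\alpha_g(\psi(f)a)=\psi(gf)\alpha_g(a).
\label{equiv}
\end{equation}
By (\ref{commute}), the range of $\psi$ generates
a commutative unital $C^*$-algebra $C(\Omega)$.

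For $\omega\in\Omega$, the state $f\mapsto\psi(f)(\omega)$ is a probability
measure on $Y$. Let $r(\omega)\in Y$ be its barycenter.
Then $f\circ r=\psi(f)$ for every continuous affine function $f$.
These functions determine the topology of $Y$, so $r$ is continuous.
Since $C(\Omega)$ commutes with $A$, the formula
\[
\rho(f\otimes a)=(f\circ r)a
\]
defines a homomorphism $\rho:C(Y)\otimes A\to\mathfrak A(A)$
with $\rho(1\otimes a)=a$.
By (\ref{equiv}) it is equivariant on the elements $f\otimes a$
with $f$ affine.
These generate $C(Y)\otimes A$ by the Stone--Weierstrass theorem,
and so $\rho$ is equivariant.

It remains to lift $\rho$.
Let $\{h_i\}$ be a finite partition of unity on $Y$, and pick $y_i$ in the
support of $h_i$.
Lift the column $((h_i\circ r)^{1/2})_i$ to a contractive column $(s_i)_i$
over $C_b([1,\infty),\tilde A)$.
The map $x\mapsto\sum_is_i^*x(y_i)s_i$ from $C(Y,A)$ to $C_b([1,\infty),A)$ is
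a ccp lift of $x\mapsto\rho(\sum_ih_i\otimes x(y_i))$.
The latter maps converge pointwise to $\rho$
as the diameters of the supports tend to zero.
Theorem \ref{Arveson} completes the proof.
\end{proof}

To obtain a $KK^G$-class from $\rho$, we use the extension associated with an
asymptotic morphism, as in \cite{CH}.

\begin{thm}\label{retract}
Let $j_A:A\to C(Y)\otimes A$ be given by $j_A(a)=1\otimes a$.
There exists $z\in KK^G(C(Y)\otimes A,A)$ such that $KK^G(j_A)\cdot z=1_A$.
\end{thm}
\begin{proof}
Let $D$ be the algebra of pairs $(x,b)$, where $x\in C(Y)\otimes A$ and
$b\in C_b([1,\infty),A)$ lifts $\rho(x)$.
With $\pi(x,b)=x$, we have an equivariant extension
\[
0\longrightarrow C_0([1,\infty),A)\longrightarrow D
\overset{\pi}{\longrightarrow}C(Y)\otimes A\longrightarrow0.
\]
In particular $D$ is separable.
The kernel is equivariantly contractible, the quotient is amenable,
and $\pi$ has a ccp section by Lemma \ref{mean}.
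So $KK^G(\pi)$ is invertible by Corollary \ref{invertible}.

Define equivariant homomorphisms $i:A\to D$ and $\ev:D\to A$ by
$i(a)=(1\otimes a,a)$ and $\ev(x,b)=b(1)$.
Then $\pi\circ i=j_A$ and $\ev\circ i=\id_A$.
We may therefore take $z=KK^G(\pi)^{-1}\cdot KK^G(\ev)$.
\end{proof}

\section{Equivariant $KK$-theory of amenable actions}

Throughout this section, we assume that $G$ is coarsely embeddable.
This means that there is a map $f$ from $G$ to a Hilbert space such that
\[
d_+(g)=\sup_h\lVert f(hg)-f(h)\rVert^2
\]
is finite for each $g$, and
\[
d_-(g)=\inf_h\lVert f(hg)-f(h)\rVert^2
\]
is a proper function on $G$.
Exact groups and groups with the Haagerup property are coarsely embeddable
(see \cite[Chapters 5 and 12]{BO}).
The group $G$ may have torsion.

The following lemma is due to Skandalis, Tu and Yu \cite{STY}.
We include a proof.

\begin{lem}\label{Y}
There exists $Y$ as in Section 4 such that
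$C(Y)\otimes\mathsf N\cong0$ in $KK^G$.
\end{lem}
\begin{proof}
Let $Y$ be the set of kernels $k:G\times G\to\R$ that are
conditionally of negative type and satisfy
\[
d_-(g^{-1}h)\leq k(g,h)\leq d_+(g^{-1}h).
\]
It contains the kernel $\lVert f(g)-f(h)\rVert^2$.
It is convex, compact and metrizable under pointwise convergence,
and $G$ acts affinely by $(sk)(g,h)=k(s^{-1}g,s^{-1}h)$.
Assign the number $k(e,g)$ to the arrow of $G\ltimes Y$ given by $g$
from $g^{-1}k$ to $k$.
This function is continuous and proper.
It is conditionally of negative type because $(g^{-1}k)(e,g^{-1}h)=k(g,h)$.
By Theorem \ref{Tu}, the weak equivalence $1_{C(Y)}\otimes\mathsf D$ is
invertible in $KK^{G\ltimes Y}$, and hence in $KK^G$.
\end{proof}

\begin{thm}\label{full}
Let $A$ and $B$ be $G$-algebras.
\begin{enumerate}
\item If $A$ is amenable, then $A\in\CI$.
\item If $A$ or $B$ is amenable, then
$p_\E^*:KK^G(A,B)\to RKK^G(\E;A,B)$ is bijective.
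\end{enumerate}
\end{thm}
\begin{proof}
Take $Y$ as in Lemma \ref{Y}.
If $A$ is amenable, then by Theorem \ref{retract} the object
$\mathsf N\otimes A$ is a retract of
$\mathsf N\otimes C(Y)\otimes A\cong0$.
Theorem \ref{MN} gives (1), and also (2) in this case.

Suppose that $B$ is amenable and let $x\in KK^G_*(\mathsf N\otimes A,B)$. Then
\[
x\cdot KK^G(j_B)=KK^G(j_{\mathsf N\otimes A})\cdot(1_{C(Y)}\otimes x)=0,
\]
because this product factors through $C(Y)\otimes\mathsf N\otimes A$.
Theorem \ref{retract}, applied to $B$, implies $x=0$.
Now (2) follows from Theorem \ref{MN} (1).
\end{proof}

Together with Theorem \ref{MN} (2) and (3), this yields the following.

\begin{cor}\label{BC}
The group $G$ satisfies the Baum--Connes conjecture with coefficients in
every amenable $G$-algebra.
A $KK^G$-morphism between amenable $G$-algebras is invertible as soon as
its restriction to every finite subgroup is invertible.
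\end{cor}

We can now prove the uniqueness part of the classification.

\begin{thm}\label{unique}
Let $\alpha$ and $\beta$ be amenable outer actions of $G$
on a Kirchberg algebra $A$. The following are equivalent.
\begin{enumerate}
\item $\alpha$ and $\beta$ are $KK$-trivially cocycle conjugate.
\item There are a unitary representation $\pi$ of $G$ on a nonzero separable
Hilbert space $\mathcal H$ and a continuous map
$\theta:\E\to\Aut(A\otimes\K(\mathcal H))$ such that $KK(\theta(m))=1$ and
\[
\theta(gm)\circ(\alpha_g\otimes\Ad\pi_g)
=(\beta_g\otimes\Ad\pi_g)\circ\theta(m)
\]
for all $g\in G$ and $m\in\E$.
\end{enumerate}
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2).
Let $(\mu,u)$ be a $KK$-trivial cocycle conjugacy and
let $\pi$ be the left regular representation.
The unitary $w=\sum_hu_h\otimes e_{h,h}$ satisfies
$w(\alpha_g\otimes\Ad\pi_g)(w^*)=u_g\otimes1$.
So the constant map $\theta=(\mu\otimes\id)\circ\Ad w$ will do.

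(2)$\Rightarrow$(1).
By Morita invariance, $\theta$ defines an invertible element of
$RKK^G(\E;(A,\alpha),(A,\beta))$.
By Theorem \ref{full}, the functor $p_\E^*$ is fully faithful on amenable
$G$-algebras. Hence this element is $p_\E^*(x)$ for an invertible $x$.
Forgetting $G$ and evaluating at a point of $\E$, we see that
the class underlying $x$ is $1_A$.
As $A$ is either unital or stable, Theorem \ref{GS} (3) applies.
\end{proof}

\section{A proper model for the trivial action}

In this section and the next, $G$ is a nontrivial torsion-free group,
not necessarily coarsely embeddable.
The algebra constructed below is the suspension of an ideal in the algebra that
Higson, Kasparov and Trout \cite{HKT} attach to the real Hilbert space
$\ell^2_\R(G)$.
Only finite dimensional Bott periodicity is needed.

\begin{prop}\label{model}
There exist a nuclear proper $G$-algebra $L$ and an invertible element of
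$RKK^G(\E;\C,L)$.
\end{prop}
\begin{proof}
For a Euclidean space $V$, let $\Cl(V)$ be the complex Clifford algebra,
regarded as ungraded.
It is generated by self-adjoint elements $\gamma(v)$,
linear in $v\in V$, with $\gamma(v)^2=\lvert v\rvert^2$.
For a nonempty finite set $F\subset G$ of even cardinality, let $J_F$ consist of
the functions
\[
f\in C_0\bigl([0,\infty)\times\R^F,\Cl(\R e_0\oplus\R^F)\bigr)
\]
such that $f(0,v)\in\Cl(\R^F)$, and $f(t,v)=0$ whenever $\lvert v\rvert\leq t$.
Here $e_0$ is an additional unit vector.
For $F\subset F'$, define $i:J_F\to J_{F'}$ by
\[
i(f)(t,v,w)=\kappa_{t,w}(f(r,v)),\qquad
w\in\R^{F'\setminus F},\quad r=(t^2+\lvert w\rvert^2)^{1/2},
\]
where $\kappa_{t,w}$ is induced by the isometry that fixes $\R^F$ and sends
$e_0$ to $(te_0+w)/r$.
For $r=0$ we use the inclusion of $\Cl(\R^F)$.
These maps form an inductive system, and left translation of the sets $F$ makes
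its limit $J$ a nuclear $G$-algebra.

We show that $J$ is proper.
For $g\in F$, multiplication by $v_g^2/(t^2+\lvert v\rvert^2)$ is compatible
with the connecting maps, and so defines
a positive central multiplier $m_g$ of $J$.
All finite sums of distinct $m_g$ are at most $1$.
Hence the $m_g$ define an equivariant unital homomorphism from $C(\bar\E)$ to
the center of the multiplier algebra.
Since $\sum_{g\in F}m_g>1/2$ on the region $\lvert v\rvert>t$,
the closure of $C_0(\E)J$ contains every $J_F$.
Thus $J$ is a $G\ltimes\E$-algebra.

For a unit vector $\xi\in\R^F$ and $I=(-1/2,1/2)$, define
$b_\xi:C_0(I)\to J_F$ by
\[
b_\xi(f)(t,v)=f(\gamma(te_0+v-\xi)).
\]
This function vanishes outside the open ball of radius $1/2$ about $(0,\xi)$,
on which $\lvert v\rvert>1/2>t$. So it does belong to $J_F$.
Moreover $i\circ b_\xi=b_\xi$.

We claim that $b_\xi:C_0(I)\to J$ is a $KK$-equivalence.
Since $\lvert F\rvert$ is even, $\Cl(\R^F)$ is a full matrix algebra.
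It contains a self-adjoint unitary $\ep$ anticommuting with $\gamma(\R^F)$.
Sending $\gamma(e_0)$ to $\ep$ and to $-\ep$, and gluing the two half spaces,
we obtain
\begin{align*}
J_F&\cong C_0(\{(t,v)\in\R\times\R^F\mid\lvert v\rvert>\lvert t\rvert\})
\otimes\Cl(\R^F)\\
&\cong C_0(S^{\lvert F\rvert-1}\times\R^2)\otimes\Cl(\R^F),
\end{align*}
where the point of the sphere is $v/\lvert v\rvert$.
The sphere has odd dimension, so both $K$-groups are $\Z$.
The group $K_0$ is detected by restriction to any slice $\{u\}\times\R^2$.
If $F'\neq F$, then $i(J_F)$ vanishes on the slices with
$u\in\R^{F'\setminus F}$. Hence $K_0(J)=0$.
The group $K_1$ is generated by the Bott element of any open ball.
The map $b_\xi$ is functional calculus of the irreducible Clifford
multiplication $t\ep+\gamma(v-\xi)$, and so it sends a generator of
$K_1(C_0(I))$ to such a Bott element.
As this holds for every $F$ containing the support of $\xi$, the map
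$b_\xi:C_0(I)\to J$ is an isomorphism on $K_1$.
The claim follows from the universal coefficient theorem,
which holds for inductive limits of type I algebras.

The resolvents at $\pm\sqrt{-1}$ of $\gamma(te_0+v-\xi)$ and
$\gamma(te_0+v-\eta)$ differ by at most $\lvert\xi-\eta\rvert$.
Therefore $\xi\mapsto b_\xi(f)$ is uniformly continuous for each $f$, and
extends to the unit sphere of $\ell^2_\R(G)$.
We have $g(b_\xi(f))=b_{g\xi}(f)$.
All the $b_\xi$ are $KK$-equivalences, because the sphere is path connected.

Choose a cut-off function $h:\E\to[0,1]$, so that the sum
$\sum_gh(g^{-1}m)$ is locally finite and equal to $1$.
Then $\xi(m)(g)=h(g^{-1}m)^{1/2}$ defines a continuous equivariant map
from $\E$ to the unit sphere.
The family $\{b_{\xi(m)}\}_m$ is a $G\ltimes\E$-homomorphism
\[
b:C_0(\E,C_0(I))\to C_0(\E,J).
\]
As $\E$ is convex, $b$ is non-equivariantly homotopic over $\E$ to a constant
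family.
Since $G$ is torsion-free, $b$ is thus a weak equivalence.
The groupoid $G\ltimes\E$ is proper, hence amenable, and so
$b$ is invertible by Theorem \ref{Tu}.
By Bott periodicity, $L=C_0(\R)\otimes J$ has the required properties.
\end{proof}

\section{Classification of amenable outer actions}

Since $G$ is torsion-free, it acts freely and properly on
the contractible space $\E$.
The locally compact metrizable space $X=\E/G$ is therefore a model of $BG$
\cite{Do}. We fix a base point $m_0\in\E$.

A principal $\Aut(A)$-bundle over $X$ becomes trivial over $\E$.
It is thus given by a continuous map $c:G\times\E\to\Aut(A)$ with
\[
c(gh,m)=c(g,hm)\circ c(h,m),
\]
and we refer to $c$ itself as a bundle.
An isomorphism from $c$ to $c'$ is a continuous map $\theta:\E\to\Aut(A)$ with
\[
\theta(gm)\circ c(g,m)=c'(g,m)\circ\theta(m).
\]
It is based if $\theta(m_0)=\id$.
The isomorphism classes form the homotopy set $[BG,B\Aut(A)]$, and
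the based isomorphism classes form $[BG,B\Aut(A)]_0$.
We regard an action $\alpha$ as the bundle $c(g,m)=\alpha_g$,
and write $B\alpha$ for its class in either set.

We let $\A_c$ be the $G\ltimes\E$-algebra $C_0(\E,A)$ with the action
$(gf)(gm)=c(g,m)(f(m))$.
We use two standard facts: a fiber bundle over $X$ with contractible fiber has
a section \cite{Do}, and $U(A)$ is contractible in the strict topology
when $A$ is stable.

\begin{lem}\label{invariant}
Let $\alpha$ and $\beta$ be actions of $G$ on a stable Kirchberg algebra $A$.
\begin{enumerate}
\item For any $\alpha$-cocycle $u$, there is a strictly continuous map
$w:\E\to U(A)$ with $w(gm)=u_g\alpha_g(w(m))$.
\item If $\alpha$ and $\beta$ are $KK$-trivially cocycle conjugate, then
$B\alpha=B\beta$ in $[BG,B\Aut(A)]_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Such a map is a section of a bundle over $X$ with fiber $U(A)$.

(2) Let $(\mu,u)$ be a $KK$-trivial cocycle conjugacy and take $w$ as in (1).
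Then $\theta(m)=\mu\circ\Ad w(m)$ is an isomorphism from $\alpha$ to $\beta$.
By the Kirchberg--Phillips theorem \cite[Theorem C]{Ga},
$\theta(m_0)$ is asymptotically inner.
So there is a path $\{\mu_t\}_{t\in[0,1]}$ in $\Aut(A)$
from $\id$ to $\theta(m_0)^{-1}$.
Choose a continuous $h:\E\to[0,1]$ with $h(m_0)=1$ whose support $K$ is compact
and has pairwise disjoint translates.
Replace $\theta(m)$ by $\theta(m)\circ\mu_{h(m)}$ on $K$, and make the
corresponding change on each translate of $K$.
The result is a based isomorphism.
\end{proof}

\begin{lem}\label{bundle}
Let $A$ be a stable Kirchberg algebra and let $c,c'$ be $\Aut(A)$-bundles.
\begin{enumerate}
\item If $\A_c$ and $\A_{c'}$ are $KK^{G\ltimes\E}$-equivalent,
then $c$ and $c'$ are isomorphic.
\item Let $q_0,q_1$ be continuous $c$-equivariant maps from $\E$ to the nonzero
projections of $A$, with the same class in $KK^{G\ltimes\E}(C_0(\E),\A_c)$.
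Then there is a continuous $c$-equivariant map $v:\E\to A$
with $v^*v=q_0$ and $vv^*=q_1$.
\end{enumerate}
\end{lem}
\begin{proof}
The Morita equivalence between $G\ltimes\E$ and $X$ identifies
$KK^{G\ltimes\E}$ with $KK^X$ \cite{LG}.
It takes $\A_c$ to the algebra $\Gamma_c$ of $C_0$-sections of the associated
locally trivial bundle over $X$ with fiber $A$.
This algebra is separable and has primitive ideal space $X$.
It is the closure of an increasing union of ideals, each obtained by
finitely many extensions from algebras of the form $C_0(Z,A)$.
Hence it is nuclear, and it is $\mathcal O_\infty$-stable
by \cite[Sections 3 and 4]{TW}.
The space of unitaries from the Hilbert module $A$ onto $\ell^2(\N,A)$ is
homeomorphic to $U(A)$.
A section of the associated bundle gives $\Gamma_c\cong\ell^2(\N,\Gamma_c)$ as
Hilbert modules, so $\Gamma_c$ is stable.
Thus Theorem \ref{Gabe} applies, and (1) follows.

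For (2), regard $q_0$ and $q_1$ as sections over $X$.
Theorem \ref{Gabe} (2) gives a path $\{w_t\}_{t\geq0}$ in $U(\Gamma_c)$ such
that $w_tq_0w_t^*\to q_1$ uniformly on compact subsets of $X$.
For a sufficiently fast growing continuous function $t:X\to[0,\infty)$,
the section $w(x)=w_{t(x)}(x)$ satisfies
$\lVert w(x)q_0(x)w(x)^*-q_1(x)\rVert<1/2$ for all $x\in X$.
Let $v$ be the partial isometry in the polar decomposition of $q_1wq_0$.
\end{proof}

The next proof is Meyer's argument \cite[Section 3]{M},
with the algebra $L$ in place of that of Higson and Kasparov.

\begin{prop}\label{existstable}
Let $A$ be a stable Kirchberg algebra.
For any $\Aut(A)$-bundle $c$, there are a strongly stable amenable outer action
$\alpha:G\curvearrowright A$ and a based isomorphism from $c$ to $\alpha$.
\end{prop}
\begin{proof}
Take $L$ as in Proposition \ref{model} and put $B=L\otimes_{C_0(\E)}\A_c$.
This is a proper, hence amenable, $G$-algebra.
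As a $C^*$-algebra it is $L\otimes A$, which is nuclear and
$KK$-equivalent to $A$.

The coordinate projections $p_1,p_2:\E\times\E\to\E$ are equivariantly
homotopic, because $\E$ is convex.
By homotopy invariance of bundles over $(\E\times\E)/G$, the
$G\ltimes(\E\times\E)$-algebras $p_1^*\A_c$ and $p_2^*\A_c$ are isomorphic.
Regarding all algebras as lying over the first copy of $\E$, we get
\begin{align*}
C_0(\E,B)
&\cong C_0(\E,L)\otimes_{C_0(\E\times\E)}p_2^*\A_c\\
&\cong C_0(\E,L)\otimes_{C_0(\E\times\E)}p_1^*\A_c
\cong C_0(\E,L)\otimes_{C_0(\E)}\A_c.
\end{align*}
By Proposition \ref{model}, the last algebra is
$KK^{G\ltimes\E}$-equivalent to $\A_c$.

By Theorem \ref{GS} (1), $B$ is $KK^G$-equivalent to an amenable outer action
$\beta$ on a stable Kirchberg algebra.
Tensoring with $\id_\K$, we may assume that $\beta$ is strongly stable.
By the Kirchberg--Phillips theorem, we may assume that it acts on $A$.
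Lemma \ref{bundle} (1) gives an isomorphism $\theta$ from $c$ to $\beta$.
Put $\alpha_g=\theta(m_0)^{-1}\circ\beta_g\circ\theta(m_0)$.
Then $m\mapsto\theta(m_0)^{-1}\circ\theta(m)$ is a based isomorphism
from $c$ to $\alpha$.
\end{proof}

In the unital case we use Theorem \ref{full} (2) with the source algebra $\C$,
which is in general not amenable.

\begin{prop}\label{existunital}
Suppose that $G$ is exact and let $A$ be a unital Kirchberg algebra.
For any $\Aut(A)$-bundle $c$, there are an amenable outer action
$\alpha:G\curvearrowright A$ and a based isomorphism from $c$ to $\alpha$.
\end{prop}
\begin{proof}
Put $B=A\otimes\K$ and let $e_{1,1}\in\K$ be a minimal projection.
Proposition \ref{existstable} gives a strongly stable amenable outer action
$\beta$ on $B$ and an isomorphism $\theta$ from $c\otimes\id_\K$ to $\beta$.
The projections $q_0(m)=\theta(m)(1\otimes e_{1,1})$ satisfy
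$q_0(gm)=\beta_g(q_0(m))$, and so define a class in $RKK^G(\E;\C,B)$.
By Theorem \ref{full} (2), this class is $p_\E^*(y)$
for some $y\in KK^G(\C,B)$.

Choose $u$ and $q$ representing $y$ as in Theorem \ref{GS} (2), and
choose $w$ for $u$ as in Lemma \ref{invariant} (1).
The projections $q_1(m)=w(m)^*qw(m)$ satisfy $q_1(gm)=\beta_g(q_1(m))$.
Multiplication by $w$ is a unitary from $q_1C_0(\E,B)$ onto $C_0(\E,qB)$,
and it intertwines the actions given by $\beta_g$ and $u_g\beta_g(\cdot)$.
Hence the class of $q_1$ is also $p_\E^*(y)$.
Take $v$ as in Lemma \ref{bundle} (2), and define isomorphisms
$\psi(m):A\to qBq$ by
\[
\psi(m)(a)=w(m)v(m)\,\theta(m)(a\otimes e_{1,1})\,v(m)^*w(m)^*.
\]
They depend continuously on $m$ and satisfy
$\psi(gm)\circ c(g,m)=\beta^u_g\circ\psi(m)$.
The restriction of $\beta^u$ to the full corner $qBq$ is amenable and outer.
We may therefore take
$\alpha_g=\psi(m_0)^{-1}\circ\beta^u_g\circ\psi(m_0)$, with the based
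isomorphism $m\mapsto\psi(m_0)^{-1}\circ\psi(m)$.
\end{proof}

We arrive at the main theorem.
Recall from Theorem \ref{OS} that a non-exact group has no amenable action on
a unital Kirchberg algebra.

\begin{thm}\label{unital}
Let $G$ be a countable torsion-free exact group and
let $A$ be a unital Kirchberg algebra.
\begin{enumerate}
\item The map $\alpha\mapsto B(\alpha\otimes\id_\K)$ is a bijection from the
$KK$-trivial cocycle conjugacy classes of amenable outer actions of $G$ on $A$
onto the image of
\[
[BG,B\Aut(A)]_0\longrightarrow[BG,B\Aut(A\otimes\K)]_0.
\]
\item The map $\alpha\mapsto B\alpha$ is a bijection from the
very strong cocycle conjugacy classes of amenable outer actions of $G$ on $A$
onto $[BG,B\Aut(A)]$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The map is well defined by Lemma \ref{invariant} (2).
It is injective by Theorem \ref{unique}, applied with the trivial representation
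on $\ell^2(\N)$.
Its range is as stated by Proposition \ref{existunital}.

(2) If $u_g=\lim_tv_t\alpha_g(v_t^*)$, then the actions
$\Ad v_t\circ\alpha\circ\Ad v_t^*$ converge pointwise to $\alpha^u$.
They define a bundle over $X\times[0,\infty]$, and so $B\alpha=B\alpha^u$.
Thus the map is well defined.
It is surjective by Proposition \ref{existunital}.

Let $\theta$ be an isomorphism between the bundles $\alpha$ and $\beta$.
As in Theorem \ref{unique}, its class is $p_\E^*(x)$ for an invertible
$x\in KK^G((A,\alpha),(A,\beta))$.
Each $\theta(m)$ is unital, and hence
\[
p_\E^*(KK^G(\iota_A)\cdot x)=p_\E^*(KK^G(\iota_A)).
\]
Since $\beta$ is amenable, Theorem \ref{full} (2) gives
$KK^G(\iota_A)\cdot x=KK^G(\iota_A)$.
By Theorem \ref{GS} (3), $\alpha$ and $\beta$ are
very strongly cocycle conjugate.
\end{proof}

\begin{cor}
Let $G$ be a countable torsion-free exact group and let $D$ be a strongly
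self-absorbing Kirchberg algebra, such as $\mathcal O_2$ or $\mathcal O_\infty$.
Then $G$ has exactly one amenable outer action on $D$
up to very strong cocycle conjugacy.
\end{cor}
\begin{proof}
The group $\Aut(D)$ is contractible by \cite[Theorem 2.3]{DP}.
\end{proof}

\begin{ex}
We use Dadarlat's computation of homotopy groups \cite{D}.

(1) Let $G=\Z^2$, so that every action is amenable.
An action is locally $KK$-trivial exactly when its classifying map
$\T^2\to B\Aut(A\otimes\K)$ is trivial on $\pi_1$.
Such based maps are classified by elements
$x\in\pi_1(\Aut(A\otimes\K))\cong KK^1(A,A)$.
The structure group reduces to $\Aut(A)$ exactly when the associated bundle of
projections equivalent to $1\otimes e_{1,1}$ has a section.
The obstruction to this is $K_0(x)([1])\in K_1(A)$.
So we recover the classifying set of \cite[Theorem 8.6]{IM1}.

(2) Let $A=\mathcal O_n$ with $n$ finite.
Suppose that $G$ is exact and that $BG$ has a model of dimension at most three.
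The group $\pi_k(\Aut(\mathcal O_n))$ is $\Z/(n{-}1)\Z$ for odd $k$ and
is trivial for even $k$.
Stabilization is an isomorphism on $\pi_1$,
and every automorphism of $\mathcal O_n$ is $KK$-trivial.
Hence the cocycle conjugacy classes of amenable outer actions of $G$ on
$\mathcal O_n$ correspond to $H^2(G,\Z/(n{-}1)\Z)$.
This applies to torsion-free subgroups of finite index in $SL_3(\Z)$ and
to torsion-free lattices in $SL_3(\mathbb Q_p)$, all of which have property (T).
\end{ex}

\bigskip

We turn to the non-unital case, in which non-exact groups also occur.

\begin{thm}\label{stable}
Let $G$ be a countable torsion-free group and
let $A$ be a stable Kirchberg algebra.
The map $\alpha\mapsto B\alpha$ is a surjection from the
$KK$-trivial cocycle conjugacy classes of amenable outer actions of $G$ on $A$
onto $[BG,B\Aut(A)]_0$.
If $G$ is coarsely embeddable, in particular if $G$ is exact,
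then it is a bijection.
\end{thm}
\begin{proof}
Combine Lemma \ref{invariant} (2), Proposition \ref{existstable} and
Theorem \ref{unique}, the last with $\mathcal H=\C$.
\end{proof}

\begin{rem}\label{open}
We do not know whether the map in Theorem \ref{stable} is injective for every
torsion-free group.
It would suffice to prove Theorem \ref{full} (1) without coarse embeddability.

The case of Theorem \ref{full} (2) in which only $B$ is amenable is different.
If it holds for a torsion-free group $G$, then Proposition \ref{model} yields
a weak equivalence from $\C$ to the proper algebra $L$, and so the
Baum--Connes assembly map of $G$ is injective.
A torsion-free group for which injectivity fails has been announced in
\cite{OAI}.
For such a group no space $Y$ as in Lemma \ref{Y} exists, and
the remaining case would need an argument beyond Theorem \ref{retract}
and Tu's theorem.
\end{rem}

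\end{document}
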